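# The sharp Sobolev threshold for the logarithmic Schrödinger equation is 7/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flow of the logarithmic Schrödinger equation on $\mathbb R^d$ or $\mathbb T^d$ preserves $H^s$, $s\ge0$, if and only if $s<7/2$. This holds in every dimension, for both signs of the nonlinearity and globally in time. No weight, symmetry or non-vanishing assumption is made on the data. In particular, $H^3$ regularity propagates, which answers a question of Carles and Gallagher and of Carles, Hayashi and Ozawa.

## 1. Introduction

Let $\mathbb M=\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with $d\ge1$, and let $\lambda\in\mathbb R\setminus\{0\}$. We study
$$
i\partial_tu+\Delta u+\lambda F(u)=0,\qquad u(0)=u_0,\qquad F(u)=u\log|u|^2. \tag{1.1}
$$
We use the following known result.

**Theorem A** (Cazenave–Haraux [CH], Hayashi–Ozawa [HO], Carles–Hayashi–Ozawa [CHO]). *For $u_0\in H^1(\mathbb M)$, equation (1.1) has a unique distributional solution $u\in C(\mathbb R;H^1)$. Any two solutions satisfy*
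$$
\|u(t)\|_{H^1}\le e^{2|\lambda t|}\|u_0\|_{H^1},\qquad \|u(t)-\tilde u(t)\|_{L^2}\le e^{2|\lambda t|}\|u_0-\tilde u_0\|_{L^2}.
$$
*The flow extends continuously to $L^2$ and preserves $H^s$ for $0\le s\le1$.*

### Previous results

Higher regularity is delicate because $F$ is not Lipschitz at $0$.

* Carles and Gallagher [CG] propagated $H^2$ regularity for data in a weighted space. Hayashi and Ozawa [HO] replaced the weight by the condition $F(u_0)\in L^2$. On $\mathbb R^d$ they obtain $H^2$ for $\lambda>0$ and $H^2_{\rm loc}$ for $\lambda<0$.
* Whether $H^3$ propagates, even locally in time, is raised in [CG, §2.3] and stated as an open problem in [C, Remark 2.5] and [CHO, §1]. Numerical tests in [BCST] had suggested a negative answer.
* The strongest results we know are those of Chauleur and Ferriere [CF], for $d=1$. They propagate $H^3$ for a short time on a bounded interval with Neumann conditions, for odd data whose only zero is a simple zero at the origin. They also show that the $H^s$ norm blows up instantly for $s>7/2$ when the data are odd with $u_0'(0)\ne0$.

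For general data, the whole range $2<s\le7/2$ was open, even for $d=1$.

### New results

**Theorem 1.** *Let $1\le s<7/2$. For every $u_0\in H^s(\mathbb M)$, the solution belongs to $C(\mathbb R;H^s)$ and*
$$
\|u(t)\|_{H^s}\le Ce^{C|t|}\|u_0\|_{H^s},\qquad C=C(d,s,\lambda). \tag{1.2}
$$
*The map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$ for every $T$.*

**Theorem 2.** *Let $u_0\in H^2(\mathbb M)$ be odd in $x_1$, with $\partial_1u_0|_{x_1=0}\not\equiv0$. There is $T>0$ such that $u\notin L^1(I;H^{7/2})$ for every nonempty open interval $I\subset[-T,T]$. Moreover, $u(t)\notin H^{7/2}$ for a dense $G_\delta$ set of $t\in[-T,T]$.*

Theorem 2 applies to suitable $C_c^\infty$ data. Hence **for $s\ge0$, the flow preserves $H^s(\mathbb M)$ if and only if $s<7/2$.** By even reflection and rescaling, Theorem 1 also makes the $H^3$ result of [CF] global in time and removes its assumptions on symmetry and zeros.

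### Method

We start from two ideas that Pineau and Taylor [PT] used for power nonlinearities $|u|^{p-1}u$.

1. The singularities of the nonlinearity at the zeros of $u$ can be integrated. In $L^2$ this gains half a derivative over the Hölder exponent. The phenomenon goes back to Bourdaud–Meyer [BM] and Oswald [O]; see also [HSW].
2. Away from the paraboloid $\tau=-|\xi|^2$, the equation is elliptic. Near it, one time derivative replaces two space derivatives, as in Kato [K].

These ideas give the range $s<\min(p+\frac52,\,2p+1)$ in [PT], and $s<\min(p+\frac52,\,3p)$ for $d=1$. The logarithm corresponds to $p=1$, where both ranges become $s<3$ and miss $H^3$.

We go further by using the gain at the zeros twice. The equation forces $|\partial_tu|\lesssim|\Delta u|$ up to lower order terms. So wherever $u$ crosses zero in time, it is also curved in some space direction. Proposition 3.2 turns this into the missing half derivative.

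We must also avoid logarithmic losses at top order. This is done in Proposition 4.1, a frequency-localized form of the cancellation found in [CH]. Theorem 2 sharpens the odd-data argument of [CDW, CF, PT].

## 2. Notation and elementary inequalities

Functions on $\mathbb T^d$ are viewed as periodic functions on $\mathbb R^d$. We write $\|\cdot\|_2$ for the norm of $L^2(\mathbb M)$ and $\|\cdot\|$ for that of $L^2(\mathbb R\times\mathbb M)$. The letters $N,L,L'$ denote elements of $\{1,2,4,\dots\}$. Implicit constants depend only on $d$, $\lambda$ and the exponents.

Put $z=(t,x)$, $\zeta=(\tau,\xi)$ and $[\zeta]=(\tau^2+|\xi|^4)^{1/4}$. For $y=(y_0,\mathbf y)\in\mathbb R^{1+d}$ put $r\circ y=(r^2y_0,r\mathbf y)$. A space-time multi-index $\alpha$ has parabolic order $|\alpha|_*=2\alpha_0+\alpha_1+\dots+\alpha_d$.

A *parabolic cubic* is a linear combination of monomials $z^\alpha$ with $|\alpha|_*\le3$. If $p$ is a parabolic cubic, then $\partial_tp$ and $\partial_j^2p$ are affine in $x$ and independent of $t$.

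Let $P_N$ be the inhomogeneous spatial Littlewood–Paley projections. For $N\ge2$ the symbol is $\psi(\xi/N)$, with $\psi$ supported in $\frac12\le|\xi|\le2$. Let $\Pi_{\le N}$ be a smooth, parabolically rescaled space-time multiplier, equal to $1$ for $[\zeta]\le N$ and to $0$ for $[\zeta]\ge2N$. Set $\Pi_1=\Pi_{\le1}$, $\Pi_L=\Pi_{\le L}-\Pi_{\le L/2}$ and $\Pi_{>N}=1-\Pi_{\le N}$.

Fix $\sigma\in[2,7/2)$ and define
$$
E_N(w)=\Big\|\min\Big(1,\frac{1+[\zeta]}N\Big)^{\sigma}\widehat w\Big\|_{L^2_\zeta}.
$$
With $\omega(y)=(1+|y|)^{-d-10}$, put
$$
\Omega_Ng(z)=\int\omega(y)\,g(z+N^{-1}\circ y)\,dy,\qquad \|g\|_\omega^2=\int\omega|g|^2\,dy .
$$
The operators $\Omega_N$ are uniformly bounded on $L^2$.

For $a,b\ge0$ let
$$
\Phi(b,a)=\frac{b^2}{a+b},\qquad\Phi(0,0)=0 .
$$
This function is increasing in $b$, decreasing in $a$, and $1$-Lipschitz in each variable. It satisfies
$$
\Phi(b,a)\le\min(b,b^2/a),\qquad\Phi(b_1+b_2,a)\le2\Phi(b_1,a)+2\Phi(b_2,a). \tag{2.1}
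$$

**Lemma 2.1.** *For $a,b\in\mathbb C$,*
$$
|F(a)-F(b)|\le2|a-b|\big(1+\big|\log\max(|a|,|b|)\big|\big), \tag{2.2}
$$
$$
|F(a+b)+F(a-b)-2F(a)|\lesssim\Phi(|b|,|a|). \tag{2.3}
$$
*If $p$ is a polynomial of degree at most $3$ with $\frac12\le\|p\|_\omega\le1$, then*
$$
\big\|\log|p|\big\|_\omega\lesssim1. \tag{2.4}
$$

*Proof.* For $|b|\le|a|$, write $F(a)-F(b)=(a-b)\log|a|^2+2b\log(|a|/|b|)$ and use $\log x\le x-1$. This gives (2.2).

For $c>0$ we have $F(ca)=cF(a)+ca\log c^2$, so both sides of (2.3) are homogeneous of degree one. On $|a|+|b|=1$ the left side is bounded, and it is $O(|b|^2)$ for $|b|\le\frac14$ by Taylor's formula. This gives (2.3).

Let $B$ be the unit ball centered at $y$. Equivalence of norms on polynomials gives $(1+|y|)^{-3}\lesssim\sup_B|p|\lesssim(1+|y|)^3$. The Remez inequality [BG], applied to the real or imaginary part of $p$, gives
$$
\big|\{y'\in B:|p(y')|\le\varepsilon\sup\nolimits_B|p|\}\big|\lesssim\varepsilon^{1/3}.
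$$
Thus $\int_B\log^2|p|\lesssim\log^2(2+|y|)$, and (2.4) follows. ∎

The next lemma is the half-derivative gain in one variable. Splitting into intervals of monotonicity is a standard device here; compare [PT, §3].

**Lemma 2.2.** *For $g\in H^2(\mathbb M)$, $r>0$ and $1\le j\le d$,*
$$
\|\Phi(r|\partial_jg|,|g|)\|_2\lesssim r^{3/2}\|g\|_{H^2}.
$$

*Proof.* By (2.1), monotonicity and Fubini's theorem, we may assume that $g$ is real and $d=1$. Let $J$ be a component of $\{g'\ne0\}$ and let $S=\sup_J|g'|$. Since $g'$ tends to zero at the ends of $J$, we have $S^2\le2\int_J|g'g''|$. Since $g$ is monotone on $J$,
$$
\int_J\Phi(r|g'|,|g|)^2\le r^4S^3\int_J\frac{|g'|}{(|g|+rS)^2}\le2r^3S^2 .
$$
Now sum over $J$. ∎

## 3. A parabolic Hardy inequality

This section does not use the equation. The model for the first lemma is $f=t+x^2$.

**Lemma 3.1.** *Let $f$ be smooth and real on a compact rectangle $I\times J\subset\mathbb R^2$, with $|f_t|\ge1$ and $|f_{xx}|\ge1$. Then for $\eta>0$,*
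$$
\int_I\big|\{x\in J:|f(t,x)|\le\eta\}\big|^2\,dt\lesssim\eta^2\log(1+|I|/\eta).
$$

*Proof.* Changing the signs of $f$ and $t$, we may assume $f_{xx}\ge1$ and $f_t\ge1$. Let $n(t)=\min_Jf(t,\cdot)$. Then $n(t')-n(t)\ge t'-t$ for $t'>t$. Hence $|n(t)|\ge|t-t_0|$ for some $t_0\in I$.

On each side of its minimum point, $f(t,\cdot)$ is monotone and $f_x^2\ge2(f-n(t))$. The set in question is empty if $n(t)>\eta$. Otherwise its length is at most
$$
2\int_{\max(n(t),-\eta)}^{\eta}\frac{dy}{\sqrt{2(y-n(t))}}\lesssim\frac{\eta}{\sqrt{\eta+|n(t)|}}\le\frac{\eta}{\sqrt{\eta+|t-t_0|}} .
$$
Square and integrate. ∎

**Proposition 3.2.** *Let $w\in L^2(\mathbb R\times\mathbb M)$, $v=\Pi_{\le N}w$, $1\le j\le d$ and*
$$
\beta_j=\min\big(|\partial_tv|,\ |\partial_j^2v|+|\partial_jv|\big).
$$
*Then*
$$
\big\|\Omega_N\Phi(N^{-2}\beta_j,|v|)\big\|\lesssim E_N(w).
$$

*Proof.* Take $j=1$. Write $x=(x_1,x')$, $r=1/N$, $\beta=\beta_1$ and $g=\Phi(r^2\beta,|v|)$. Fix $\varepsilon>0$ with $\frac72-2\varepsilon>\sigma$.

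Let $\mathcal A$ denote averaging over $[x_1-r,x_1+r]$. Since $g\ge0$ and $\omega$ is essentially constant on unit balls, $\Omega_Ng\lesssim\Omega_N\mathcal Ag$. It therefore suffices to bound $\|\mathcal Ag\|$.

**Step 1: local amplitudes.** For $L\le N$ put
$$
v_L=\Pi_Lw,\qquad b_L=\sum_{L'\le L}(L'/L)^4\,\Omega_{L'}|v_{L'}| .
$$
We have $v_L=\Pi_{\le2L}v_L$, and $\Pi_{\le 2L}$ has a rescaled Schwartz kernel. Hence $|\partial^\alpha v_L|\lesssim L^{|\alpha|_*}\Omega_L|v_L|$, and so
$$
|\partial^\alpha v_L|\lesssim L^{|\alpha|_*}b_L\ \text{ for all }\alpha,\qquad|\partial^\alpha\Pi_{\le L}w|\lesssim L^{|\alpha|_*}b_L\ \text{ for }|\alpha|_*\ge4. \tag{3.1}
$$
The form of $\omega$ also gives
$$
b_L(z+L^{-1}\circ y)\approx b_L(z)\quad\text{for }|y|\lesssim1. \tag{3.2}
$$

**Step 2: a stopping scale.** Let $c>0$ be a small constant. Given $z$ with $\beta(z)>0$, choose $B\in2^{\mathbb Z}$ with $B\le\beta(z)<2B$. Let $L\le N$ be the largest dyadic number with
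$$
L^2b_L(z)\ge cB(L/N)^\varepsilon. \tag{3.3}
$$
Such an $L$ exists when $c$ is small, because $B\le|\partial_tv(z)|\lesssim\sum_{L\le N}L^2b_L(z)$.

This partitions $\{\beta>0\}$ into Borel sets $X_{L,B}$. On $X_{L,B}$ we have
$$
L'^2b_{L'}<cB(L'/N)^\varepsilon\qquad\text{for }L<L'\le N. \tag{3.4}
$$
Put $X_L=\bigcup_BX_{L,B}$. We claim that
$$
\|\mathcal A(1_{X_L}g)\|\lesssim(L/N)^{7/2-2\varepsilon}\|b_L\|. \tag{3.5}
$$
The claim proves the proposition. Indeed, $\|v_L\|\lesssim(N/L)^\sigma E_N(w)$. Since $\sigma<4$, the same bound holds for $\|b_L\|$. We can then sum (3.5) over $L\le N$.

For $L=N$, (3.3) gives $g\le r^2\beta\lesssim b_N$ on $X_N$, so (3.5) holds. Now let $L<N$. Tile space-time by dyadic boxes $Q$ with time length $L^{-2}$ and spatial sides $L^{-1}$. Fix $Q$ and $B$ such that $X=X_{L,B}\cap Q$ contains a point $z_0$.

**Step 3: removing large oscillations.** We construct a smooth function $\tilde v$, equal to $v$ near $X$, and a parabolic cubic $p$ such that
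$$
|\partial^\alpha(\tilde v-p)|\le B/16\quad\text{on }\overline Q,\qquad|\alpha|_*\le2. \tag{3.6}
$$
This is a truncation of Calderón–Zygmund type. In this step the implicit constants do not depend on $c$.

Let $p$ be the parabolic cubic Taylor polynomial of $\Pi_{\le2L}w$ at $z_0$. By (3.1), (3.2) and (3.4) with $L'=2L$,
$$
|\partial^\alpha(\Pi_{\le2L}w-p)|\lesssim cBL^{|\alpha|_*-2}\quad\text{on }\overline Q
$$
for $|\alpha|_*=4,5$. Integrating from $z_0$ gives the same bound successively for $|\alpha|_*=3,2,1,0$.

For $2L<L'\le N$, choose a smooth $\chi_{L'}$ with the following properties:

* $\chi_{L'}=1$ near $X$;
* $\chi_{L'}$ is supported in $\{z+L'^{-1}\circ y:z\in X,\ |y|\le4\}$;
* $|\partial^\alpha\chi_{L'}|\lesssim L'^{|\alpha|_*}$.

One obtains it by mollifying the indicator of the corresponding set with $|y|<2$. By (3.1), (3.2) and (3.4),
$$
|\partial^\alpha(\chi_{L'}v_{L'})|\lesssim cB(L'/N)^\varepsilon\qquad\text{everywhere, for }|\alpha|_*\le2.
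$$
Set $\tilde v=\Pi_{\le2L}w+\sum_{2L<L'\le N}\chi_{L'}v_{L'}$. Summing the geometric series and fixing $c$ small gives (3.6).

**Step 4: sublevel sets.** Let $\pi_k(a)=\operatorname{Re}(e^{-ik\pi/3}a)$ for $k=0,1,2$. For a given $a\in\mathbb C$, the inequality $|\pi_k(a)|\ge|a|/2$ fails for at most one $k$. So for any two complex numbers, some $k$ works for both.

At each point of $X$, either $|\partial_1v|\ge B/2$, or both $|\partial_tv|\ge B$ and $|\partial_1^2v|\ge B/2$. By (3.6), $X$ is covered by the boundedly many sets
$$
D=\{z\in\overline Q:\pm\pi_k\partial_1p\ge B/8\},
$$
$$
D'=\{z\in\overline Q:\pm\pi_k\partial_tp\ge B/8,\ \ \pm\pi_k\partial_1^2p\ge B/8\},
$$
where all choices of $k$ and of signs are allowed. Put $f=16\pi_k(\tilde v)/B$.

* A set $D$ meets each $x_1$-line in at most two intervals, and $|\partial_1f|\ge1$ on them. So $D\cap\{|f|\le\eta\}$ meets each such line in length at most $4\eta$.
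* For fixed $x'$, a set $D'$ is a rectangle in $(t,x_1)$, because $\partial_tp$ and $\partial_1^2p$ are affine in $x$ and independent of $t$. On it, $|\partial_tf|\ge1$ and $|\partial_1^2f|\ge1$. So Lemma 3.1 applies.

For $n\ge0$, let $S_n(t,x')$ be the length of
$$
\{x_1:(t,x_1,x')\in X,\ |v|\le2^nr^2B\}.
$$
Put $\Lambda=\log(2N/L)$. We apply the two observations with $\eta=16\cdot2^nr^2$, and also use the trivial bound $S_n\le L^{-1}$. This gives
$$
\|S_n(\cdot,x')\|_{L^2_t}\lesssim\min\big(2^nr^2\Lambda^{1/2},\,L^{-2}\big).
$$
On $X$ we have $g\lesssim r^2B\sum_{n\ge0}2^{-n}1_{\{|v|\le2^nr^2B\}}$. Therefore, for each $x'$,
$$
\|1_Xg\|_{L^2_tL^1_{x_1}}\lesssim r^2B\sum_{n\ge0}\min\big(r^2\Lambda^{1/2},2^{-n}L^{-2}\big)\lesssim r^4B\Lambda^{3/2}.
$$
The operator $\mathcal A$ maps $L^1_{x_1}$ to $L^2_{x_1}$ with norm $(2r)^{-1/2}$. Integrating in $x'$, we get
$$
\|\mathcal A(1_Xg)\|_{L^2(\mathbb R^{1+d})}\lesssim r^{7/2}B\Lambda^{3/2}L^{-(d-1)/2}. \tag{3.7}
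$$

**Step 5: summation.** By (3.2) and (3.3), the set $X_{L,B}\cap Q$ is empty unless
$$
B\lesssim(N/L)^\varepsilon L^2L^{(d+2)/2}\|b_L\|_{L^2(Q)} .
$$
Sum (3.7) over these dyadic $B$ and use $\Lambda^{3/2}\lesssim(N/L)^\varepsilon$. The result is
$$
\|\mathcal A(1_{X_L\cap Q}\,g)\|_{L^2(\mathbb R^{1+d})}\lesssim(L/N)^{7/2-2\varepsilon}\|b_L\|_{L^2(Q)} .
$$
The function on the left is supported in $Q$ and its two neighbors in the $x_1$ direction. We may therefore square and sum over $Q$, taking one period of boxes in the case of the torus. This gives (3.5). ∎

## 4. The nonlinearity near the paraboloid

Fix $\theta\in C_c^\infty((-5,-\frac15))$ with $\theta=1$ on $[-4,-\frac14]$. For $N\ge2$, let $K_N$ be the multiplier with symbol $\theta(\tau/N^2)\psi(\xi/N)$. Thus
$$
K_Ng(z)=\int K(y)\,g(z+N^{-1}\circ y)\,dy
$$
for a Schwartz function $K$.

Since $\theta$ vanishes near $0$, all moments of $K$ in $y_0$ vanish, for each fixed $\mathbf y$. Since $2\cos\tau-2\ne0$ on the support of $\theta$, there is a Schwartz function $K'$ with
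$$
K(y)=K'(y_0+1,\mathbf y)+K'(y_0-1,\mathbf y)-2K'(y). \tag{4.1}
$$

**Proposition 4.1.** *Let $\ell:\mathbb M\to\mathbb R$ satisfy $|\nabla\ell|\lesssim1$, and put $G(w)=F(w)-\ell w$. Let $w\in L^2(\mathbb R\times\mathbb M)$, $N\ge2$ and $v=\Pi_{\le N}w$. Then, pointwise,*
$$
\big|\operatorname{Im}\big(\overline{K_Nw}\,K_NG(w)\big)\big|\lesssim|K_Nw|\Big(\Omega_N\Phi(N^{-2}|\partial_tv|,|v|)+e\Big),
$$
*for a function $e$ with $\|e\|\lesssim E_N(w)$.*

*Proof.* Put $r=1/N$. For fixed $z=(t,x)$, let $\mathsf w(y)=w(z+r\circ y)$ and $\mathsf v(y)=v(z+r\circ y)$. Let $p$ be the parabolic cubic Taylor polynomial of $\mathsf v$ at $0$. Define
$$
e(z)=\|\mathsf w-\mathsf v\|_\omega+\|\mathsf v-p\|_\omega+\|\partial_{y_0}(\mathsf v-p)\|_\omega .
$$
For fixed $y$, the quantities $(\mathsf v-p)(y)$ and $\partial_{y_0}(\mathsf v-p)(y)$ are, as functions of $z$, Fourier multipliers applied to $v$. By Taylor's formula for $e^{i\zeta\cdot(r\circ y)}$, their symbols are $O\big((1+|y|)^4(r[\zeta])^4\big)$ on $[\zeta]\le2N$. Also $\|w-v\|\lesssim E_N(w)$ and $\int\omega(y)(1+|y|)^8dy<\infty$. Plancherel's theorem now gives $\|e\|\lesssim E_N(w)$.

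Write $W=K_Nw(z)=\int K\mathsf w$. By the vanishing moments of $K$,
$$
K_N(\ell w)(z)=\ell(x)W+\int K(y)\big(\ell(x+r\mathbf y)-\ell(x)\big)(\mathsf w-p)\,dy=\ell(x)W+O(e).
$$

Let $\kappa=\|p\|_\omega+\|\mathsf w-p\|_\omega$. We may assume $\kappa>0$. Using $F(a)=\kappa F(a/\kappa)+a\log\kappa^2$ and $\int Kp=0$, we obtain
$$
\int KF(\mathsf w)=W\log\kappa^2+\int KF(p)+\kappa\int K\big[F(\mathsf w/\kappa)-F(p/\kappa)\big]. \tag{4.2}
$$
The last term is $O(e)$. If $\|\mathsf w-p\|_\omega\ge\kappa/2$, this follows from $|F(a)|\lesssim1+|a|^2$. Otherwise $\frac12\le\|p/\kappa\|_\omega\le1$, and (2.2) bounds the term by
$$
C\int\omega\,|\mathsf w-p|\,\big(1+\big|\log|p/\kappa|\big|+|\mathsf w/\kappa|\big).
$$
This is $O(\|\mathsf w-p\|_\omega)$ by the Cauchy–Schwarz inequality and (2.4).

Since $p$ is affine in $y_0$, (4.1) and (2.3) give
$$
\Big|\int KF(p)\Big|\lesssim\int\omega\,\Phi(|\partial_{y_0}p|,|p|)\lesssim\int\omega\,\Phi(|\partial_{y_0}\mathsf v|,|\mathsf v|)+e .
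$$
The second inequality uses that $\Phi$ is Lipschitz. The last integral equals $\Omega_N\Phi(r^2|\partial_tv|,|v|)(z)$.

The remaining terms, $\ell(x)W$ and $W\log\kappa^2$, are real multiples of $W$. They do not contribute to the imaginary part. ∎

**Lemma 4.2.** *Let $a(t,x)$ be bounded together with all its derivatives. Then, with constants depending on these bounds,*
$$
\|K_N(aw)\|+\|[K_N,a]\partial_jw\|\lesssim E_N(w).
$$

*Proof.* Both operators are bounded on $L^2$, uniformly in $N$. For the second, this follows by integrating by parts in
$$
N\int K(y)\big(a(z+N^{-1}\circ y)-a(z)\big)\,\partial_{y_j}\big[w(z+N^{-1}\circ y)\big]\,dy .
$$
This handles the part of $w$ with $|\xi|>N/8$, whose norm is $O(E_N(w))$.

The part with $|\xi|\le N/8$ is annihilated by $K_N$, even after multiplication by a function with spatial spectrum in $|\xi|\le N/4$. The function $a$ differs from such a function by $O(N^{-5})$ in $L^\infty$. So this part contributes $O(N^{-4}\|w\|)=O(E_N(w))$. ∎

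## 5. A gauge transformation and lower order bounds

In this section and in Proposition 6.1, $u\ne0$ is a solution given by Theorem A, and we assume
$$
1\le s_0<\tfrac52,\qquad\mu=s_0-1,\qquad\sigma=s_0+1,\qquad M:=\sup_{|t|\le1}\|u(t)\|_{H^{s_0}}<\infty. \tag{5.1}
$$
On $\mathbb R^d$, neither $F(u)$ nor $\partial_tu$ need belong to $L^2$. A change of phase removes this difficulty.

**Lemma 5.1.** *There is a smooth function $\rho>0$ on $\mathbb M$ such that $|\nabla^k\log\rho|\lesssim_k1$ for all $k\ge1$, and*
$$
\|\rho\|_2+\sup_{|t|\le1}\big\||u(t)|^{1+2/d}\rho^{-2/d}\big\|_2\lesssim M .
$$

*Proof.* Let $\nu(x)=(1+|x|^2)^{-(d+1)/2}$ and set
$$
\rho^2=\nu*\int_{-1}^1\big(|u|^2+|\nabla u|^2\big)\,dt .
$$
Clearly $\|\rho\|_2\lesssim M$. The derivative bounds follow from $|\nabla^k\nu|\lesssim_k\nu$.

The continuity equation $\partial_t|u|^2=-2\operatorname{div}\operatorname{Im}(\bar u\nabla u)$ gives
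$$
\big|\partial_t(\nu*|u|^2)\big|\lesssim\nu*(|u|^2+|\nabla u|^2).
$$
Hence $\nu*|u(t)|^2\lesssim\rho^2$ for $|t|\le1$. On every unit cube $J$ we therefore have $\|u(t)\|_{L^2(J)}\lesssim\inf_J\rho$. To conclude, divide the Gagliardo–Nirenberg inequality
$$
\int_J|u|^{2+4/d}\lesssim\|u\|_{L^2(J)}^{4/d}\|u\|_{H^1(J)}^2
$$
by $(\inf_J\rho)^{4/d}$ and sum over $J$. ∎

Put
$$
\ell=\log\rho^2,\qquad U=e^{-i\lambda t\ell}u,\qquad G(a)=F(a)-\ell a=\rho F(a/\rho).
$$
For $|t|\le1$ we have $\|U(t)\|_{H^{s_0}}\lesssim M$ and
$$
i\partial_tU+\Delta U+2iA\cdot\nabla U+qU+\lambda G(U)=0, \tag{5.2}
$$
where $A=\lambda t\nabla\ell$ is real and $q=i\operatorname{div}A-|A|^2$. We cut off $A$ and $q$ smoothly outside $|t|\le1$, so that they and all their derivatives are bounded.

Call a function $a$ on $\mathbb M$ *dominated* if $|a|\lesssim\sum_{k=1}^3|U(t_k,\cdot+h_k)|$ for some $|t_k|,|h_k|\le1$. We have the pointwise bound
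$$
|a|\big(1+\big|\log(|a|/\rho)\big|\big)^n\lesssim_n\rho+|a|^{1+2/d}\rho^{-2/d},
$$
and $\rho(\cdot+h)\approx\rho$ for $|h|\le1$. So Lemma 5.1 gives, for dominated $a$,
$$
\big\|a\big(1+\big|\log(|a|/\rho)\big|\big)^n\big\|_2\lesssim_nM. \tag{5.3}
$$
In particular $\|G(a)\|_2\lesssim M$. If $a$ and $b$ are dominated, then (2.2), Hölder's inequality and (5.3) give
$$
\|G(a)-G(b)\|_2\lesssim_\varepsilon\|a-b\|_2^{1-\varepsilon}M^\varepsilon\qquad(0<\varepsilon<1). \tag{5.4}
$$

Define
$$
\|g\|_Z=\sup_{|t|\le1}\|g(t)\|_{H^\mu}+\sup_{-1\le t<t'\le1}\frac{\|g(t)-g(t')\|_2}{|t-t'|^{\mu/2}} .
$$

**Lemma 5.2.** $\ \|U\|_Z+\|\nabla U\|_Z+\|G(U)\|_Z\lesssim M$.

*Proof.* We first prove $\|G(U(t))\|_{H^\mu}\lesssim M$. Let the subscripts $\pm$ denote translation by $\pm re_j$, where $0<r\le1$. Then
$$
(G(U))_\pm=G(U_\pm)-(\ell_\pm-\ell)U_\pm .
$$
By (5.4), $\|(G(U))_+-G(U)\|_2\lesssim_\varepsilon r^{1-\varepsilon}M$. This suffices if $\mu<1$.

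If $1\le\mu<3/2$, then $\|U\|_{H^2}\lesssim M$. With $b=U_+-U$, the second difference $(G(U))_++(G(U))_--2G(U)$ equals
$$
\big[G(U_-)-G(U-b)\big]+\big[F(U+b)+F(U-b)-2F(U)\big]-\sum_\pm(\ell_\pm-\ell)U_\pm .
$$
We estimate the three terms in $L^2$.

* The first is $O(r^{3/2}M)$, by (5.4) with $\varepsilon=\frac14$.
* By (2.3), the second is pointwise at most $C\Phi(r|\partial_jU|,|U|)+C|b-r\partial_jU|$. It is $O(r^{3/2}M)$ by Lemma 2.2.
* The sum in the third equals $(\ell_++\ell_--2\ell)U+\sum_\pm(\ell_\pm-\ell)(U_\pm-U)$, which is $O(r^2M)$.

Thus $G(U(t))$ is $O(M)$ in $B^{3/2}_{2,\infty}\subset H^\mu$.

Equation (5.2) now gives $\|U(t)-U(t')\|_{H^{\mu-1}}\lesssim|t-t'|M$. Interpolating with the $H^{\mu+1}$ bound, we get
$$
\|U(t)-U(t')\|_{H^1}\lesssim|t-t'|^{\mu/2}M,\qquad\|U(t)-U(t')\|_2\lesssim|t-t'|^{\min(1,(\mu+1)/2)}M .
$$
The last exponent exceeds $\mu/2$. So (5.4) with small $\varepsilon$ gives the time regularity of $G(U)$. ∎

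## 6. Proof of Theorem 1

An *$s$-weight* is a sequence $m(N)$ with $m(1)=1$ and $2\le m(2N)/m(N)\le2^s$. We set $m(R)=m(N)$ for $N\le R<2N$, and
$$
\|g\|_m^2=\sum_Nm(N)^2\|P_Ng\|_2^2 .
$$
These weights play the role of Tao's frequency envelopes.

**Proposition 6.1.** *Assume (5.1), and let $1\le s<s_0+1$. There are $T\in(0,1]$ and $C$, depending only on $d,\lambda,s_0,s$, such that for every $s$-weight $m$,*
$$
\sup_{|t|\le T/2}\|u(t)\|_m\le C\big(\|u_0\|_m+M\big).
$$

*Proof.* For $R\ge1$, the sequence $\min(m(N),RN)$ is again an $s$-weight, and its norm is equivalent to the $H^1$ norm. By monotone convergence as $R\to\infty$, we may assume that $\|u(t)\|_m$ is bounded on $[-1,1]$.

If $a$ is bounded together with its derivatives, then
$$
\|P_N(aP_Lg)\|_2\lesssim\min\big(1,(L/N)^4\big)\|P_Lg\|_2 .
$$
By Schur's test, $\|U(t)\|_m\approx\|u(t)\|_m$ for $|t|\le1$, uniformly in $m$. It therefore suffices to estimate
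$$
Y(T')=\sup_{|t|\le T'}\|U(t)\|_m .
$$

**Step 1: localization in time.** Let $0<T_1<T_2\le T\le1$ and $\delta=T_2-T_1$. Choose $\chi\in C_c^\infty((-T_2,T_2))$ with $0\le\chi\le1$, with $\chi=1$ for $|t|\le T_1+\delta/2$, and with $|\chi^{(k)}|\lesssim\delta^{-k}$. Since $\chi\ge0$, we also have $|\chi'|^2\lesssim\delta^{-2}\chi$.

Put $w=\chi U$, $E_N=E_N(w)$ and
$$
f=(i\partial_t+\Delta)w=-2iA\cdot\nabla w-qw-\lambda\chi G(U)+i\chi'U. \tag{6.1}
$$
Lemma 5.2 gives $\|f\|_Z+\|\nabla w\|_Z\lesssim\delta^{-2}M$. Both functions are supported in $|t|<1$, so
$$
\sup_t\|P_Nf(t)\|_2+\|\Pi_{>N}f\|+\|\Pi_{>N}\nabla w\|\lesssim\delta^{-2}N^{-\mu}M. \tag{6.2}
$$
Here the region $|\xi|\gtrsim N$ is controlled by the $H^\mu$ bound. The region $|\tau|\gtrsim N^2$ is controlled by the Hölder bound in time, on averaging $|e^{ih\tau}-1|^2$ over $0<h<N^{-2}$.

**Step 2: away from the paraboloid.** Let $N\ge2$ and $W=K_Nw$. Then
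$$
W(t)=\int k(h)\,P_Nw(t+N^{-2}h)\,dh,\qquad\text{where }\int k(h)e^{ih\tau}dh=\theta(\tau).
$$
By Duhamel's formula,
$$
\big\|P_Nw(t+N^{-2}h)-e^{iN^{-2}h\Delta}P_Nw(t)\big\|_2\le N^{-2}|h|\sup_{t'}\|P_Nf(t')\|_2 .
$$
Since $\theta(N^{-2}\Delta)P_N=P_N$, (6.2) yields
$$
\sup_t\|W(t)-P_Nw(t)\|_2\lesssim\delta^{-2}N^{-\sigma}M. \tag{6.3}
$$

**Step 3: near the paraboloid.** Let $v=\Pi_{\le N}w$. Then $i\partial_tv=-\Delta v+f-\Pi_{>N}f$. By (6.1),
$$
|\partial_tv|\lesssim\sum_j\big(|\partial_j^2v|+|\partial_jv|\big)+e_1+e_2,
$$
where
$$
e_1=|\Pi_{>N}f|+|\Pi_{>N}\nabla w|,\qquad e_2=(\chi\mathcal L+|\chi'|)\,|U|,\qquad\mathcal L=1+\big|\log(|U|/\rho)\big| .
$$
Hence $|\partial_tv|\lesssim\sum_j\beta_j+e_1+e_2$, with $\beta_j$ as in Proposition 3.2. The properties of $\Phi$ give
$$
\Phi(N^{-2}|\partial_tv|,|v|)\lesssim\sum_j\Phi(N^{-2}\beta_j,|v|)+N^{-2}e_1+\Phi(N^{-2}e_2,|w|)+|w-v| .
$$
The third term on the right vanishes where $w=0$. Elsewhere it is at most
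$$
N^{-4}e_2^2/|w|\lesssim N^{-4}\delta^{-2}|U|\mathcal L^2\,1_{\{|t|\le1\}} .
$$
By Proposition 3.2, (6.2) and (5.3), we conclude that
$$
\big\|\Omega_N\Phi(N^{-2}|\partial_tv|,|v|)\big\|\lesssim E_N+\delta^{-2}N^{-\sigma}M. \tag{6.4}
$$

**Step 4: the energy estimate.** We have $G(w)=\chi G(U)+(\chi\log\chi^2)U$. Therefore
$$
i\partial_tW+\Delta W+2iA\cdot\nabla W+\lambda K_NG(w)=K_Ng-2i[K_N,A]\cdot\nabla w-K_N(qw),
$$
where $g=(i\chi'+\lambda\chi\log\chi^2)U$. The function $g$ vanishes for $|t|\le T_1+\delta/2$. By the decay of $K$,
$$
\|K_Ng(t)\|_2\lesssim(N^2\delta)^{-2}\delta^{-1}M\qquad\text{for }|t|\le T_1 .
$$

The function $W$ is smooth in $t$ with values in every $H^k$. Multiply its equation by $\overline W$, integrate over $\mathbb M$ and take imaginary parts. The terms are estimated as follows.

* The Laplacian contributes nothing.
* Since $A$ is real, the transport term contributes $O(\|W(t)\|_2^2)$, and $\|W\|\lesssim E_N$.
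* The nonlinear term is controlled by Proposition 4.1 and (6.4).
* The last two terms on the right are controlled by Lemma 4.2.

We obtain
$$
\Big|\frac d{dt}\|W(t)\|_2^2\Big|\le\|W(t)\|_2\,h(t),\qquad\|h\|_{L^2(-T_1,T_1)}\lesssim E_N+\delta^{-3}N^{-\sigma}M .
$$
Integrating in time and using (6.3) gives
$$
\sup_{|t|\le T_1}\|P_NU(t)\|_2\le\|P_Nu_0\|_2+CT^{1/2}E_N+C\delta^{-3}N^{-\sigma}M. \tag{6.5}
$$
This inequality is trivially true for $N=1$ as well.

**Step 5: summation and absorption.** Since $m$ is an $s$-weight and $s<\sigma$,
$$
\sum_Nm(N)^2E_N^2\lesssim\big\|m(1+[\zeta])\,\widehat w\big\|_{L^2_\zeta}^2 .
$$
Where $|\tau|\le2(1+|\xi|)^2$, we have $m(1+[\zeta])\lesssim m(1+|\xi|)$. Elsewhere $|\widehat f|=\big|\tau+|\xi|^2\big|\,|\widehat w|\gtrsim(1+[\zeta])^2|\widehat w|$. Since $s-2<\mu$, (6.2) gives
$$
\Big(\sum_Nm(N)^2E_N^2\Big)^{1/2}\lesssim T^{1/2}Y(T_2)+\big\|(1+[\zeta])^{s-2}\widehat f\,\big\|_{L^2_\zeta}\lesssim T^{1/2}Y(T_2)+\delta^{-2}M .
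$$
Multiply (6.5) by $m(N)$ and take the $\ell^2$ norm. This gives
$$
Y(T_1)\le\|u_0\|_m+C_*T\,Y(T_2)+C(T_2-T_1)^{-3}M,
$$
with $C_*$ and $C$ depending only on $d,\lambda,s_0,s$.

Fix $T$ with $C_*T\le\frac1{16}$, and put $t_n=T(1-2^{-n-1})$. Then
$$
Y(t_n)\le\|u_0\|_m+\tfrac1{16}Y(t_{n+1})+C\,8^nM .
$$
Since $Y(T)<\infty$, iteration gives $Y(T/2)\lesssim\|u_0\|_m+M$. ∎

**Proof of Theorem 1.** Theorem A gives (1.2) for $s=1$. Suppose that (1.2) holds for some $s_0\in[1,5/2)$, and let $s_0\le s<s_0+1$. Then $M\lesssim\|u_0\|_{H^s}$. Proposition 6.1 with $m(N)=N^s$ gives
$$
\sup_{|t|\le T/2}\|u(t)\|_{H^s}\le C\|u_0\|_{H^s}.
$$
Since $T$ and $C$ do not depend on the data, iterating in time gives (1.2) for $s$. Three applications of this step cover the ranges $s<2$, $s<3$ and $s<7/2$.

It remains to prove continuity. Choose $s_0\in[1,5/2)$ and $s'$ with $s_0\le s<s'<s_0+1$. Let $\mathcal K\subset H^s$ be compact. Pick dyadic numbers $1=N_0<N_1<\cdots$ such that
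$$
\sum_{N\ge N_k}N^{2s}\|P_Nu_0\|_2^2\le4^{-k}\qquad(u_0\in\mathcal K,\ k\ge1).
$$
Put $m(N)=2^{(s'-s)k}N^s$ for $N_k\le N<N_{k+1}$. This is an $s'$-weight, $\mathcal K$ is bounded in $\|\cdot\|_m$, and $m(N)/N^s\to\infty$.

By Proposition 6.1, the high-frequency tails of $u(t)$ tend to zero in $H^s$, uniformly for $|t|\le T/2$ and $u_0\in\mathcal K$. Together with the $L^2$ continuity in Theorem A, this shows that $u\in C([-T/2,T/2];H^s)$ and that $u$ depends continuously on $u_0$ in this space. Iterating in time completes the proof. ∎

## 7. Proof of Theorem 2

By uniqueness, $u(t)$ is odd in $x_1$. By Theorem 1, $u\in C(\mathbb R;H^2)$. Write $x=(x_1,x')$ and $\mathcal H=L^2_{x'}$. If $d=1$, take $\mathcal H=\mathbb C$ and omit the integrals in $x'$.

We have the embedding $H^2\subset C^{1,1/2}_{x_1}(\mathcal H)$. So the trace $\gamma(t)=\partial_1u(t,0,\cdot)$ is continuous in $t$ with values in $\mathcal H$, and
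$$
u(t,x_1,\cdot)/x_1\to\gamma(t)\quad\text{in }\mathcal H\text{ as }x_1\to0,
$$
uniformly for $|t|\le1$. Since $\gamma(0)\ne0$, there are a test function $\varphi(x')$ and $T\in(0,1]$ such that $\operatorname{Re}\int\gamma(t)\varphi\,dx'>0$ for $|t|\le T$.

Let $I\subset[-T,T]$ be a nonempty open interval, and take a nonzero $\eta\in C_c^\infty(I)$ with $\eta\ge0$. Define the odd function
$$
h(x_1)=\iint F(u)\,\eta(t)\varphi(x')\,dt\,dx' .
$$
For small $x_1>0$,
$$
\frac{h(x_1)}{x_1}=\log x_1^2\iint\frac u{x_1}\,\eta\varphi+\iint F\Big(\frac u{x_1}\Big)\eta\varphi .
$$
The first integral has a nonzero limit as $x_1\to0$. The second is bounded, because $|F(a)|\lesssim1+|a|^2$. Hence there is $c>0$ such that
$$
|h(x_1)|\ge c\,x_1\log(1/x_1)\qquad\text{for small }x_1>0. \tag{7.1}
$$

Suppose that $u\in L^1(I;H^{7/2})$. The equation gives
$$
\lambda h=\iint(i\eta'u-\eta\Delta u)\,\varphi\,dt\,dx'\in H^{3/2}_{x_1}.
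$$
Since $h$ is odd, Fourier inversion and the Cauchy–Schwarz inequality give
$$
|h(x_1)|\lesssim\int\min(1,x_1|\xi|)\,|\widehat h(\xi)|\,d\xi\lesssim x_1\sqrt{\log(1/x_1)}\;\|h\|_{H^{3/2}} .
$$
On the torus the integral is replaced by a sum. This contradicts (7.1), so $u\notin L^1(I;H^{7/2})$.

Finally, the sets $\{t\in[-T,T]:\|u(t)\|_{H^{7/2}}\le n\}$ are closed, by lower semicontinuity of the norm. We have just shown that they contain no interval. By Baire's theorem, the complement of their union is a dense $G_\delta$ set. ∎
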